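# Sharp bounds for modular representation growth and for maximal subgroups of groups of Lie type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that an almost simple group of Lie type of rank $r$ over $\mathbb F_q$ has at most $(\frac14+o(1))r^{5/3}+O(r\log\log 2q)$ conjugacy classes of maximal subgroups. The exponent $5/3$ and the constant $1/4$ are both best possible. The linear bound predicted by Guralnick, Larsen and Tiep is therefore false in general. We prove it outside type $A$, for groups containing all diagonal automorphisms, and for algebraic groups. We also determine the order of magnitude of the restricted representation growth of a simple algebraic group, uniformly in the characteristic.

## 1. Introduction

For a finite group $G$, let $m(G)$ be the number of conjugacy classes of maximal subgroups.

Let $\mathbf G$ be a simply connected simple algebraic group over an algebraically closed field of characteristic $p>0$. Let $\Phi$ be its root system, $r$ its rank and $h$ its Coxeter number. Write $L(\lambda)$ for the simple module of highest weight $\lambda$. Let $R_n(\mathbf G)$ be the number of $p$-restricted weights $\lambda$ with $\dim L(\lambda)\le n$, and put
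$$\zeta_{\mathbf G}(\sigma)=\sum_{\lambda\text{ restricted}}(\dim L(\lambda))^{-\sigma}.$$

### Previous results

In characteristic zero, Larsen and Lubotzky [LL] showed that the exponent of representation growth is $2/h$. Guralnick, Larsen and Manack [GLM] proved that $R_n\le n$, that $\zeta(\sigma)\to1$ as $r\to\infty$, and that there are $O(r)$ classes of maximal closed subgroups. These arguments rest on Weyl's dimension formula, which fails in characteristic $p$.

The best general bounds we know of in characteristic $p$ are due to Guralnick, Larsen and Tiep [GLT]. They proved $R_n\le n^{3.8}$ in type $A$, $R_n\le n^{2.5}$ in the other types, and $R_n\le n$ when $p=2$. For almost simple groups of Lie type they deduced
$$m(G)=O(r^6+r\log\log q),$$
improving on Liebeck, Martin and Shalev [LMS]. They added: "One should be able to replace $r^6$ by $r$." For classical groups of dimension $n$, Häsä [Hä] bounded the number of classes of core-free maximal subgroups by $2n^{5.2}+n\log_2\log_2q$.

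### New results

**Theorem 1.** *Let $G$ be a finite almost simple group whose socle $G_0$ is of Lie type, of untwisted rank $r$ over $\mathbb F_q$.*

*(a) For every $\varepsilon>0$,*
$$m(G)\le \tfrac14\,r^{5/3}+O_\varepsilon\big(r^{3/2+\varepsilon}+r\log\log 2q\big).$$

*(b) There are infinitely many simple groups $G=\mathrm{PSL}_{r+1}(q)$, with $q\le r^{O(1)}$, such that*
$$m(G)\ge\tfrac14\,r^{5/3}-O(r^{4/3}).$$

*(c) If $G_0$ is neither linear nor unitary, or if $G$ contains all inner-diagonal automorphisms of $G_0$, then $m(G)=O(r+\log\log 2q)$.*

In particular $m(G)=O((\log|G|)^{5/6})$ for these groups, and the exponent $5/6$ is optimal.

**Theorem 2.** *A simple algebraic group of rank $r$ in characteristic $p$ has $O(r)$ classes of maximal closed subgroups of positive dimension, uniformly in $p$. For a classical group, all but $O_\varepsilon(r^{1/2+\varepsilon})$ of these classes consist of subspace stabilizers.*

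**Theorem 3.** *The following statements hold in every characteristic $p>0$.*

*(a) $R_n(\mathbf G)\le n$ for all $\mathbf G$ and all $n$.*

*(b) $R_n(\mathbf G)\asymp\min(n^{2/h},p^r)$, with constants depending only on $\Phi$.*

*(c) For each $\sigma>0$, we have $\zeta_{\mathbf G}(\sigma)\to1$ as $r\to\infty$, uniformly in $p$. Hence $R_n(\mathbf G)\le n^\sigma$ for all $n$ and $p$ once $r\ge r_0(\sigma)$.*

The main new tool is a substitute for Weyl's formula. For an integer $m$, let $[m]_p$ be the distance from $m$ to $p\mathbb Z$ if $p\nmid m$, and put $[m]_p=p$ if $p\mid m$. Let $\rho$ be half the sum of the positive roots.

**Theorem 4.** *There is a constant $c_\Phi>0$ such that, for every prime $p$ and every restricted weight $\lambda$,*
$$\dim L(\lambda)\ge c_\Phi\prod_{\alpha\in\Phi^+}\big[\langle\lambda+\rho,\alpha^\vee\rangle\big]_p .$$

The only input from modular representation theory in its proof is the linkage principle. For the growth of dimensions along families of weights with $p\gg0$, see [BL].

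Only Theorem 1 uses the classification of finite simple groups. We write $\tau(n)=O_\varepsilon(n^\varepsilon)$ for the number of divisors of $n$. Implied constants never depend on $p$.

## 2. Proof of Theorem 4

Let $X$ be the weight lattice, $E=X\otimes\mathbb R$, $W$ the Weyl group, and $N=|\Phi^+|=rh/2$. The group $W_a=W\ltimes\mathbb Z\Phi$ is generated by the reflections in the hyperplanes $\langle y,\alpha^\vee\rangle=k$, with $\alpha\in\Phi$ and $k\in\mathbb Z$. Put
$$K=\{x\in E: 0\le\langle x,\alpha^\vee\rangle\le1\text{ for all simple }\alpha\},\qquad \Psi_x=\{\alpha\in\Phi^+:\langle x,\alpha^\vee\rangle\in\mathbb Z\}.$$
We construct test functions that isolate one point of a $W_a$-orbit. The construction is a form of the classical Bezoutian determinant.

**Lemma 2.1.** *There are $c>0$ and smooth functions $\Theta_x:E\to\mathbb C$, for $x\in K$, such that:*

1. *$\Theta_x$ vanishes on $W_ax\setminus\{x\}$;*
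2. *$|\Theta_x(x)|\ge c\prod_{\alpha\in\Phi^+\setminus\Psi_x}|\sin\pi\langle x,\alpha^\vee\rangle|$;*
3. *on each compact set, the derivatives of $\Theta_x$ of order $N$ are bounded independently of $x$.*

*Proof.* Let $\omega_1^\vee,\dots,\omega_r^\vee$ be the fundamental coweights. Define a $W_a$-invariant entire map $P:E_{\mathbb C}\to\mathbb C^r$ by
$$P_j(y)=\sum_{\xi\in W\omega_j^\vee}e^{2\pi i\langle y,\xi\rangle}.$$
Its Jacobian is a $W$-anti-invariant exponential sum with highest exponent $\sum_j\omega_j^\vee$. It is therefore a nonzero multiple of the Weyl denominator of $\Phi^\vee$:
$$\det DP(y)=c_1\prod_{\alpha\in\Phi^+}\sin\pi\langle y,\alpha^\vee\rangle .$$

The stabilizer $W_x$ of $x$ in $W_a$ is a finite reflection group. Its reflecting hyperplanes are the zero sets of the functions $\ell_\alpha(y)=\langle y-x,\alpha^\vee\rangle$, for $\alpha\in\Psi_x$. Only finitely many groups $W_x$ occur for $x\in K$.

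For each of these groups, fix a system of basic polynomial invariants $Q:E_{\mathbb C}\to\mathbb C^r$. The fibres of $Q$ are the $W_x$-orbits, and $\det DQ$ is a nonzero multiple of $\prod_{\alpha\in\Psi_x}\ell_\alpha$.

We can write $P=\tilde P\circ Q$. The map $\tilde P$ is continuous, and it is holomorphic off the discriminant, so it is entire. Divide $\det DP(y)$ by $\det DQ(y)$ and let $y\to x$. This gives
$$|\det D\tilde P(Q(x))|=c_2\prod_{\alpha\in\Phi^+\setminus\Psi_x}|\sin\pi\langle x,\alpha^\vee\rangle|, \tag{2.1}$$
where $c_2>0$ depends only on $W_x$. Define
$$J(x,y)=\int_0^1D\tilde P\big((1-t)Q(x)+tQ(y)\big)\,dt,\qquad \Theta_x(y)=\det J(x,y).$$
Then
$$J(x,y)\big(Q(y)-Q(x)\big)=P(y)-P(x).$$

If $y\in W_ax\setminus\{x\}$, then $P(y)=P(x)$. On the other hand $Q(y)\ne Q(x)$, because the $W_x$-orbit of $x$ is $\{x\}$. So $J(x,y)$ is singular, which proves (1). Statement (2) follows from (2.1). For each of the finitely many maps $Q$, the function $\det J$ is entire in $(x,y)$, which proves (3). ∎

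*Proof of Theorem 4.* Let $\lambda$ be restricted and put $x=(\lambda+\rho)/p\in K$. By the linkage principle [Jan, II.6.13], $\operatorname{ch}L(\lambda)$ is an integral combination of Weyl characters $\chi(\mu)$ with $\mu$ dominant and $\mu+\rho\in W(\lambda+\rho)+p\mathbb Z\Phi$. The coefficient of $\chi(\lambda)$ is $1$. By Weyl's character formula,
$$\operatorname{ch}L(\lambda)\prod_{\alpha\in\Phi^+}(e^{\alpha/2}-e^{-\alpha/2})=\sum_{\nu/p\,\in\, W_ax}a_\nu e^\nu,\qquad a_{\lambda+\rho}=1 .$$

Apply the linear functional $e^\nu\mapsto\Theta_x(\nu/p)$. The right side becomes $\Theta_x(x)$. On the left, each weight $\eta$ of $L(\lambda)$, counted with multiplicity, contributes the iterated difference
$$p^{-N}\int_{[-1/2,1/2]^N}\Big(\prod_{\alpha\in\Phi^+}\partial_\alpha\,\Theta_x\Big)\Big(\frac{\eta+\sum_\alpha u_\alpha\alpha}{p}\Big)\,du .$$
The arguments lie in a compact set depending only on $\Phi$. Hence $|\Theta_x(x)|\ll_\Phi p^{-N}\dim L(\lambda)$.

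Finally, $p\,|\sin(\pi m/p)|\ge[m]_p$ whenever $p\nmid m$. The theorem now follows from Lemma 2.1(2). ∎

## 3. Counting restricted modules

### Proof of Theorem 3(a)

We use an elementary sumset inequality of Freiman type.

**Lemma 3.1.** *If each of the finite sets $A_1,\dots,A_a$ affinely spans $\mathbb R^r$, then $|A_1+\dots+A_a|\ge\binom{a+r}{r}$.*

*Proof.* We use induction on $a+r$. The cases $a=0$ and $r=0$ are trivial. Put $A=A_1+\dots+A_{a-1}$ and choose distinct $b,b'\in A_a$.

Consider the lines with direction $b'-b$ that meet $A+A_a$. By induction, applied to the projection along this direction, there are at least $\binom{a+r-1}{r-1}$ such lines. On each line, the last point of $A+A_a$ does not lie in $A+b$. Thus
$$|A+A_a|\ge\binom{a-1+r}{r}+\binom{a+r-1}{r-1}=\binom{a+r}{r}.\qquad∎$$

The case $p=2$ of Theorem 3(a) is [GLT, Theorem 1.1]. For $G_2$ with $p=3$ there are nine restricted modules, and the smallest dimensions are $1,7,7,27$ [Lü1], so the result holds.

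In all other cases Premet's theorem [Pr] says that a restricted $L(\lambda)$ has the same set of weights $\Pi(\lambda)$ as in characteristic zero. This set consists of the weights all of whose $W$-conjugates are $\le\lambda$. Hence $\Pi(\lambda)+\Pi(\mu)\subseteq\Pi(\lambda+\mu)$. For each fundamental weight $\omega_i$, the set $\Pi(\omega_i)$ affinely spans $E$. Lemma 3.1 therefore gives
$$\dim L\Big(\sum a_i\omega_i\Big)\ge\binom{a+r}{r},\qquad a=\sum a_i .$$
Take the largest $a$ that occurs among restricted modules of dimension at most $n$. There are exactly $\binom{a+r}{r}$ dominant weights with coefficient sum at most $a$. So $R_n\le\binom{a+r}{r}\le n$. ∎

### Proof of Theorem 3(b)

The roots in a proper subspace of $E$ form a proper parabolic subsystem. Its components have Coxeter numbers less than $h$. Consequently,
$$\text{a subspace of dimension }j,\ 0<j<r,\text{ contains fewer than }jh/2\text{ positive roots.}\tag{3.1}$$

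Given a restricted $\lambda$, put $\delta(\alpha)=[\langle\lambda+\rho,\alpha^\vee\rangle]_p$. Choose positive roots $\beta_1,\dots,\beta_r$ successively, so that $\beta_j$ minimizes $\delta$ outside the span of $\beta_1,\dots,\beta_{j-1}$. Put $d_j=\delta(\beta_j)$, so that $d_1\le\dots\le d_r$. Let $N_j$ be the number of positive roots in the span of $\beta_1,\dots,\beta_j$, with $N_0=0$. Theorem 4 gives
$$\dim L(\lambda)\gg_\Phi\prod_{j=1}^rd_j^{\,N_j-N_{j-1}} .$$

There are $O_\Phi(1)$ sequences $(\beta_j)$, so we may fix one. The number $d_j$ determines $\langle\lambda+\rho,\beta_j^\vee\rangle$ modulo $p$ up to sign. The map $X/pX\to(\mathbb Z/p)^r$ defined by the $\beta_j^\vee$ has kernel of order at most $|\det(\langle\omega_i,\beta_j^\vee\rangle)|$. So each tuple $(d_j)$ comes from $O_\Phi(1)$ restricted weights.

Write $\lfloor\log_2d_j\rfloor=u_0+\dots+u_{j-1}$ with integers $u_i\ge0$. Each tuple $(u_i)$ accounts for $O_\Phi(2^{\sum(r-i)u_i})$ weights, and their modules have dimension $\gg_\Phi2^{\sum(N-N_i)u_i}$. Summing the geometric series in $u_0$ first, and using $r/N=2/h$, we obtain
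$$R_n\ll_\Phi n^{2/h}\prod_{i=1}^{r-1}\ \sum_{u\ge0}2^{-u(i-2N_i/h)} .$$
The series converge by (3.1). Also $R_n\le p^r$ trivially.

Conversely, suppose that $\lambda$ is dominant and all coordinates of $\lambda+\rho$ are at most $\min(p,n^{1/N})$. Then $\lambda$ is restricted, and its Weyl module has dimension at most $n$. This gives the lower bound. ∎

### Proof of Theorem 3(c)

Fix $\sigma>0$. We show that $\zeta_{\mathbf G}(4\sigma)\to1$. Choose $k\ge1$ with $2/(k+1)<\sigma$. By part (b), there is a constant $Z$, independent of $p$, such that $\zeta_{\mathbf H}(\sigma)\le Z$ for all simple $\mathbf H$ of rank between $k$ and $2k+4$.

Let $\mathbf G$ be classical of large rank $r$, with the usual numbering of the Dynkin diagram. Obtain a subdiagram $J_1$ by deleting the nodes $i(k+1)\le r-k-4$, where $i\ge1$. Obtain $J_2$ by deleting the successors of these nodes instead. Then $J_1\cup J_2$ contains every node, and every component of $J_1$ or $J_2$ has rank between $k$ and $2k+4$.

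Let $D_i(\lambda)$ be the dimension of the simple module of highest weight $\lambda$ for the Levi subgroup of type $J_i$. It is a product of dimensions over the components of $J_i$. By Smith's theorem [Jan, II.2.11], $\dim L(\lambda)\ge D_i(\lambda)$.

Let $I\ne\emptyset$ be a set of nodes. At most $2|I|$ of the components meet $I$, so
$$\sum_{\operatorname{supp}\lambda=I}\big(D_1(\lambda)D_2(\lambda)\big)^{-\sigma}\le Z^{2|I|},\tag{3.2}$$
where the sum is over restricted weights.

Put $j(I)=\max_{i\in I}\min(i,r+1-i)$. If $\lambda$ has support $I$, then
$$\dim L(\lambda)\ge|W\lambda|\ge\max\big(2^{j(I)},\,(r/e)^{|I|/2}\big).\tag{3.3}$$
The first bound holds because $|W\lambda|\ge|W\omega_i|\ge2^{\min(i,r+1-i)}$ for $i\in I$. For the second, suppose that $t$ of the nodes $1,\dots,r-1$ lie in $I$. The orbit of $\lambda$ under the corresponding subgroup $S_r\le W$ has size at least $r!/(r-t)!\ge(r/e)^t$. If $|I|\ge2$ then $t\ge|I|/2$. If $|I|=1$, use $|W\lambda|\ge r$.

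Put $\eta=Z^2(r/e)^{-\sigma/2}$. We have four lower bounds for $\dim L(\lambda)$, namely $D_1(\lambda)$, $D_2(\lambda)$ and the two in (3.3). Multiplying them and using (3.2) gives
$$\zeta_{\mathbf G}(4\sigma)-1\le\sum_{I\neq\emptyset}\eta^{|I|}2^{-\sigma j(I)}\le\sum_{j\ge1}2^{-\sigma j}\big((1+\eta)^{2j}-1\big).$$
As $r\to\infty$ we have $\eta\to0$, so the right side tends to $0$. The last assertion of (c) follows from $R_n\le1+(\zeta_{\mathbf G}(\sigma)-1)n^\sigma$. ∎

### Modules of a given dimension

We use the following consequence of [Lü1, Theorem 5.1].

**(F1)** In rank $l\ge12$, a nontrivial restricted simple module of dimension less than $l^2/2$ is the natural module $L(\omega_1)$ or its dual.

**Proposition 3.2.** *For each $p$ and each $n\ge2$, there are $O_\varepsilon(n^{1/2+\varepsilon})$ pairs $(\Phi,\lambda)$ with $\Phi$ irreducible, $\lambda$ restricted and $\dim L(\lambda)=n$.*

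*Proof.* Take $r_0(\varepsilon)\ge12$ as in Theorem 3(c). The ranks between $r_0$ and $\sqrt{2n}$ contribute $O(n^{1/2+\varepsilon})$. By (F1), the ranks exceeding both numbers contribute $O(1)$. Each root system of rank at most $r_0$ with $h\ge4$ contributes $O_\varepsilon(n^{1/2})$, by Theorem 3(b). Type $A_1$ contributes at most $1$.

There remains type $A_2$, where the dimensions are well known. Write $\lambda+\rho=a\omega_1+b\omega_2$. If $a+b\le p$, then $2n=ab(a+b)$, which has at most $\tau(2n)^2$ solutions. Otherwise put $c=a+b-p>0$. Then
$$2n=ab(a+b)-(p-a)(p-b)(2p-a-b)=c\,\big(2ab+p(p-c)\big).$$
So $c$ divides $2n$, and $c$ determines both $a+b$ and $ab$. This gives at most $2\tau(2n)$ solutions. ∎

### Proof of Theorem 2

For exceptional groups, the classification in [LS2] gives a bounded number of classes. In characteristic $2$ we identify $B_r$ with $C_r$ by the bijective isogeny.

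Let the group be classical, with natural module $V$ of dimension $n$. By [LS1, Theorem 1], a maximal closed subgroup $M$ of positive dimension is either geometric, or has $M^\circ$ simple, irreducible and tensor indecomposable on $V$. The geometric subgroups comprise $O(n)$ classes of subspace stabilizers and $O(\tau(n))$ other classes.

In the remaining case $M$ is the normalizer of $M^\circ$, and $V$ is a Frobenius twist of a restricted module for $M^\circ$. That restricted module determines $M^\circ$ up to at most two conjugacy classes. Now apply Proposition 3.2. ∎

## 4. Simple groups in non-defining characteristic

For a finite nonabelian simple group $S$, let $\tilde S$ be its universal cover. We use the following known facts about irreducible modules over $\overline{\mathbb F}_p$.

**(F2)** Let $m$ be large. A faithful irreducible module for $2.A_m$ has dimension at least $2^{m/3}$ [KL, §5.3]. A nontrivial irreducible module for $A_m$, other than the fully deleted permutation module, has dimension at least $m(m-5)/4$ [Jam]. An irreducible $S_m$-module of dimension $d\ge2$ is, up to tensoring with the sign, a module $D^\mu$ with $m-\mu_1=O(\log d)$ ([GLT, Theorem 5.1]; see also [KMT]).

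**(F3)** Let $S$ be classical of rank $l\ge10$ over $\mathbb F_s$, with $p\nmid s$. Then $\tilde S$ has $O(s^l)$ irreducible modules [FG]. The nontrivial ones have dimension $\gg s^l$, and all but $O(s)$ of them have dimension $\gg s^{2l-3}$. The constants are absolute. See [LaS, GT, GMST]; these bounds are tabulated in [Hä, §3].

**(F4)** The groups $\tilde S$ of Lie type in characteristics other than $p$ have altogether $O(n)$ irreducible modules of dimension $n\ge2$ [Hä].

**Proposition 4.1.** *Fix $p$ and $n\ge2$. Consider pairs $(S,V)$, up to $\operatorname{Aut}S$, where $S$ is not of Lie type in characteristic $p$ and $V$ is an irreducible $\overline{\mathbb F}_p\tilde S$-module of dimension $n$. There are $O(n)$ such pairs. The number in which $V$ is not self-dual is at most*
$$\tfrac14n^{2/3}+O_\varepsilon(n^{1/2+\varepsilon}).$$

We first prove a lemma. Let $H=\mathbf H^F$ be a simply connected group of Lie type of rank $l$ over $\mathbb F_s$, with $p\nmid s$, and not a Suzuki or Ree group. Let $H^*$ be the dual group, which is of adjoint type.

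For a semisimple $p'$-element $t\in H^*$, let $\mathcal E_p(H,t)$ be the union of the Lusztig series $\mathcal E(H,x)$ for which the $p'$-part of $x$ is conjugate to $t$. This is a union of $p$-blocks [BM]. Let $D(t)$ be the part of $|H^*:C_{H^*}(t)|$ prime to $s$.

**Lemma 4.2.** *The blocks in $\mathcal E_p(H,t)$ contain $O_l(1)$ irreducible Brauer characters, all of degree divisible by $D(t)$. If $C_{\mathbf H^*}(t)$ is a torus, there is exactly one. It has degree $D(t)$ and is, up to sign, the restriction of a Deligne–Lusztig character.*

The divisibility statement is due to Hiss and Malle [HM]. The counting argument adapts an idea of Geck and Hiss [GH].

*Proof.* We use standard properties of Lusztig series and Lusztig induction; see [CE]. Each Brauer character in question is an integral combination of the restrictions to $p$-regular elements of characters in $\mathcal E_p(H,t)$. By Jordan decomposition, these characters have degree divisible by $D(t)$, and each series $\mathcal E(H,x)$ has $O_l(1)$ members.

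Fix representatives of the $O_l(1)$ classes of $F$-stable maximal tori of $\mathbf H^*$. We may take $x$ in one of them. Record the following data:

- this torus;
- the $p'$-part of $x$;
- the centralizer $\mathbf C=C_{\mathbf H^*}(x)$;
- the component of $Z(\mathbf C)$ containing $x$.

There are $O_l(1)$ possible records. Indeed, a torus contains at most $|W|$ conjugates of $t$. Also, $\mathbf C$ and its centre are determined by a set of roots and a subgroup of $W$.

Suppose that $x$ and $x'$ have the same record. Then $z=x^{-1}x'$ is a $p$-element of $Z(\mathbf C)^\circ$. The centralizer $\mathbf L^*$ of $Z(\mathbf C)^\circ$ is an $F$-stable Levi subgroup containing $\mathbf C$. So $\pm R_L^H$ maps $\mathcal E(L,x)$ bijectively onto $\mathcal E(H,x)$, and likewise for $x'$. Moreover $\mathcal E(L,x')=\hat z\,\mathcal E(L,x)$, where $\hat z$ is a linear character of $p$-power order.

Lusztig induction commutes with restriction to $p$-regular elements. Hence $\mathcal E(H,x)$ and $\mathcal E(H,x')$ have the same restrictions. The span of all the restrictions therefore has dimension $O_l(1)$.

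If $C_{\mathbf H^*}(t)$ is a torus, then all $x$ with $p'$-part $t$ have that torus as centralizer. Each $\mathcal E(H,x)$ is then a single Deligne–Lusztig character up to sign, of degree $D(t)$. These characters have a common restriction, which is irreducible by the divisibility statement. ∎

*Proof of Proposition 4.1.* We may assume that $n$ is large, so any fixed finite set of groups $S$ can be ignored. Constants may depend on $\varepsilon$, and we freely absorb logarithms into $n^\varepsilon$.

*Step 1: alternating groups.* By (F2), each $m$ contributes $\exp(O(\sqrt{\log n}))$ modules, since this bounds the number of partitions of integers of size $O(\log n)$. Apart from $O(1)$ deleted permutation modules, we have $m=O(\sqrt n)$. The total is $O(n^{1/2+\varepsilon})$. Together with (F4), this proves the first assertion.

*Step 2: large rank.* Choose $l_0\ge10$ such that $(l+1)/(2l-3)\le\frac12+\frac\varepsilon2$ for $l\ge l_0$. Summing (F3) over $s$, each rank $l\ge l_0$ contributes
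$$O\big(n^{2/l}+n^{(l+1)/(2l-3)}\big).$$
Only ranks $l=O(\log n)$ occur, so the total is $O(n^{1/2+\varepsilon})$. From now on the rank is bounded.

*Step 3: $\mathrm{SL}_2$, Suzuki and Ree groups.* The number of non-self-dual irreducible modules equals the number of non-real $p$-regular classes. This is at most $4$ for $\mathrm{SL}_2(s)$ and at most $2$ for ${}^2B_2(s)$. For $\mathrm{SL}_2(s)$ we have $n\in\{s,s\pm1,(s\pm1)/2\}$, so $O(1)$ values of $s$ occur.

For Suzuki and Ree groups, $O(\log n)$ values of $s$ occur. The groups ${}^2G_2(s)$ and ${}^2F_4(s)$ have $O(s)$ and $O(s^2)$ classes respectively. Their minimal degrees are $\gg s^2$ and $\gg s^5$ respectively [LaS]. So this step contributes $O(n^{1/2+\varepsilon})$.

*Step 4: the other groups of bounded rank.* Fix a type. The minimal degree is $\gg s^2$ [LaS], so $s=O(\sqrt n)$. By Lemma 4.2, the element $t=1$ contributes $O(\sqrt n)$ modules in total.

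Let $t\ne1$. Since $\mathbf H^*$ is adjoint, the root system $\Psi$ of $C_{\mathbf H^*}(t)^\circ$ is a proper subsystem. Then $D(t)$ is the value at $s$ of one of boundedly many polynomials, of degree $N-|\Psi^+|\ge1$. As $D(t)$ divides $n$, only $O(\tau(n))$ values of $s$ occur.

Fix such an $s$. There are $O(s^z)$ classes of elements $t$ for which $\Psi$ has corank $z$. For these, (3.1) gives
$$n\ge D(t)\gg s^{N-|\Psi^+|}\ge s^{zh/2}.$$
Thus each $s$ contributes $O(n^{2/h})$ modules. When $h\ge4$ the total is $O(n^{1/2}\tau(n))$.

*Step 5: $\mathrm{SL}_3(s)$ and $\mathrm{SU}_3(s)$.* Only $O(s)$ semisimple classes have a centralizer that is not a torus. As in Step 4, these contribute $O(n^{1/2}\tau(n))$.

Each remaining class gives one module. At most $|T|/w$ classes have a given type of torus $T$ as centralizer, where $w$ is the order of the relative Weyl group. The possibilities are as follows.

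| Group | Order of $T$ | Degree $n$ | $w$ |
|---|---|---|---|
| $\mathrm{SL}_3(s)$ | $s^2-1$ | $s^3-1$ | 2 |
| $\mathrm{SU}_3(s)$ | $s^2-1$ | $s^3+1$ | 2 |
| $\mathrm{SL}_3(s)$ | $(s-1)^2$ | $s^3+2s^2+2s+1$ | 6 |
| $\mathrm{SL}_3(s)$ | $s^2+s+1$ | $s^3-s^2-s+1$ | 3 |
| $\mathrm{SU}_3(s)$ | $(s+1)^2$ | $s^3-2s^2+2s-1$ | 6 |
| $\mathrm{SU}_3(s)$ | $s^2-s+1$ | $s^3+s^2-s-1$ | 3 |

For a given $n$, each row allows at most one $s$, and then $|T|=n^{2/3}+O(n^{1/3})$. If $n=s^3+as^2+O(s)$, then $n^{1/3}=s+a/3+o(1)$. So $n$ determines $a$ modulo $3$. Also, the first two rows cannot both occur. Hence the sum of $1/w$ over the rows that occur is at most $\frac12$, and there are at most $\frac12n^{2/3}+O(n^{1/3})$ modules.

The inverse-transpose automorphism takes each Deligne–Lusztig character to its complex conjugate. So the non-self-dual modules among these fall into at most $\frac14n^{2/3}+O(n^{1/3})$ orbits under automorphisms. ∎

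## 5. Proof of Theorem 1(a) and (c)

In bounded rank, $m(G)=O(\log\log2q)$ by [LMS, Theorem 1.3]. So let $G_0$ be classical, with natural module $V$ of large dimension $n$. Write $q=p^f$. The number $\omega(f)$ of prime divisors of $f$ is $O(\log\log 2q)$. At most $2r+\omega(f)+10$ maximal subgroups of $G$ contain $G_0$ [Har, Proposition 2.4].

Let $\Delta$ be the projective similarity group of $V$. A $\Delta$-class of subgroups of $G_0$ splits into at most $\kappa=|\Delta:\Delta\cap G|$ classes under $\Delta\cap G$. In the linear and unitary cases $\kappa\le n=r+1$. Under the hypotheses of (c), $\kappa\le8$.

By Aschbacher's theorem [As], in the form given in [KL, §1.2], a core-free maximal subgroup $M$ lies in one of the geometric classes $\mathcal C_1,\dots,\mathcal C_8$ or in the class $\mathcal S$. We use the following facts from [KL, Chapters 1–4].

- The reducible class $\mathcal C_1$ gives $O(n)$ classes in $G$.
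- For the other geometric subgroups, $M=N_G(M\cap G_0)$, and $M\cap G_0$ lies in one of $O(\tau(n)+\omega(f))$ $\Delta$-classes.
- If $M\in\mathcal S$, then $M=N_G(S)$ is almost simple with socle $S\le G_0$. The $\tilde S$-module $V$ is absolutely irreducible and cannot be realized over a proper subfield. If $G_0$ is linear or unitary, it is not self-dual.
- In that case the pair $(S,\overline V)$, where $\overline V=V\otimes\overline{\mathbb F}_p$, determines the $\Delta$-class of $S$.

It remains to count the socles in defining characteristic. The tensor argument below follows an idea of Seitz [Se].

**Lemma 5.1.** *The maximal subgroups $M\in\mathcal S$ whose socle is of Lie type in characteristic $p$ give $O_\varepsilon(n^{1/2+\varepsilon})$ pairs $(S,\overline V)$, up to $\operatorname{Aut}S$.*

*Proof.* Let $S$ be defined over $\mathbb F_{p^e}$. Let $A$ be its group of field and graph automorphisms, and let $\phi\in A$ be induced by the $p$th power map. Thus $\phi$ has order $e$, $2e$ or $3e$. The group $A$ is cyclic, or is the direct product of a cyclic group with $C_2$ or $S_3$. So it has $O(1)$ subgroups of each order. Inner-diagonal automorphisms fix each irreducible module up to isomorphism. Galois conjugation and duality act on irreducible modules as elements of $A$.

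By Steinberg's theorems [St], there is a unique factorization
$$\overline V=V_1\otimes\dots\otimes V_k$$
into twists of nontrivial restricted modules by powers $\phi^j$, with the exponents $j$ distinct modulo $e$. For $B_2$ and $F_4$ with $p=2$, and for $G_2$ with $p=3$, we use Steinberg's refinement instead. In it the special isogeny replaces $\phi$, and the restricted weights are supported on the short simple roots. In all cases $A$ respects these factorizations, and the stabilizer in $A$ of a factor has order at most $6$.

Let $A_V$ be the stabilizer in $A$ of the isomorphism class of $\overline V$. It permutes the $V_i$.

*Claim: $A_V$ is transitive on the factors.* Suppose not. Then $\overline V=U_1\otimes U_2$, where each $U_i$ is a nonempty $A_V$-stable product of factors. Let $S_i\cong S$ be the image of $\tilde S$ in $\mathrm{PGL}(U_i)\le\mathrm{PGL}(\overline V)$.

Let $\Gamma$ be the group of automorphisms of $\mathrm{PGL}(\overline V)$ generated by the inner automorphisms, the entrywise $p$th power map and inverse-transpose. Suppose that $g\in\Gamma$ normalizes $S$. Transporting the factorization by $g$ gives a second factorization of the module $\overline V$, with factors $U_1^a$ and $U_2^a$ for some $a\in A$. Then $a\in A_V$, so $U_i^a\cong U_i$. By Schur's lemma the two tensor structures coincide. Hence $g$ normalizes each $\mathrm{PGL}(U_i)$ and commutes with the projections $S\to S_i$. Therefore $g$ normalizes $S_1\times S_2$, and it centralizes $S_1\times S_2$ if it centralizes $S$.

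Apply this first to the elements of $\Gamma$ that define the field of $V$ and its sesquilinear form, if any. These centralize $S$. So $S_1\times S_2$ is defined over that field and preserves the form up to scalars. Being perfect, it lies in $G_0$, except possibly when $G_0$ is orthogonal and $p=2$.

In that case duality acts as an element of $A_V$, so the $U_i$ are self-dual, hence symplectic. The group $\mathrm{Sp}(U_1)\otimes\mathrm{Sp}(U_2)$ preserves a nonzero quadratic form. By irreducibility this is, up to a scalar, the only quadratic form preserved by $\tilde S$. So again $S_1\times S_2\le G_0$.

Every automorphism of $G_0$ is induced by an element of $\Gamma$. Hence $M$ normalizes $S_1\times S_2$, and maximality gives $M=N_G(S_1\times S_2)$. This is impossible because $M$ is almost simple. The claim follows.

By the claim, $n=d^k$ with $d=\dim V_1$, and $|A_V|\le6k$. After applying an automorphism we may assume that $V_1$ is restricted. By Proposition 3.2, there are $O_\varepsilon(d^{1/2+\varepsilon})$ choices for the type of $S$ and the highest weight of $V_1$.

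The index $|\langle\phi\rangle:\langle\phi\rangle\cap A_V|$ is the degree over $\mathbb F_p$ of the field of $V$, which is fixed. So there are $O(k)$ choices for $e$, and then $O(1)$ choices for $A_V$, whose order is $k$ times an integer at most $6$. These data determine $\overline V$. The total is
$$\sum_{d^k=n}O_\varepsilon(k\,d^{1/2+\varepsilon})=O_\varepsilon(n^{1/2+\varepsilon}).\qquad∎$$

Proposition 4.1 and Lemma 5.1 show that the socles of members of $\mathcal S$ form $O(n)$ $\Delta$-classes. When $\kappa\le8$ we obtain $m(G)=O(n+\omega(f))$. This proves (c), and it also proves (a) unless $G_0$ is linear or unitary.

In the linear and unitary cases only non-self-dual modules occur in $\mathcal S$. Hence
$$m(G)\le O(n+\omega(f))+n\Big(\tfrac14n^{2/3}+O_\varepsilon\big(n^{1/2+\varepsilon}+\omega(f)\big)\Big),$$
which proves (a). ∎

## 6. Proof of Theorem 1(b)

We realize the second row of the table in Section 4. Those modules are imprimitive over $\overline{\mathbb F}_p$. We choose $p$ so that they are defined over $\mathbb F_p$ but their systems of imprimitivity are not.

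Let $s\equiv1\pmod3$ be a large prime. Put $H=\mathrm{SU}_3(s)$ and $n=s^3+1$. The group $H$ is simple, has trivial Schur multiplier, and satisfies $|\operatorname{Out}H|=2$. Choose a prime $p$ with
$$p\equiv1\pmod{s^3+1},\qquad p\equiv-s\pmod{s^2-1}.$$
The congruences are compatible, because the moduli have greatest common divisor $s+1$. By Linnik's theorem we can take $p\le n^{O(1)}$. Since $p>s^3$, it does not divide $|H|$. Put $G=\mathrm{PSL}_n(p)$.

### The subgroups

Let $B=UT$ be a Borel subgroup of $H$, with $T$ cyclic of order $s^2-1$. The Weyl group acts on characters $\theta:T\to\overline{\mathbb F}_p^\times$ by $\theta\mapsto\theta^{-s}$. There are $(s-1)^2$ characters $\theta$ with
$$\theta^{s+1}\ne1\quad\text{and}\quad\theta^{s-1}\ne1 .$$
For these, Mackey's formula shows that $V_\theta=\operatorname{Ind}_B^H\theta$ is irreducible of dimension $n$. It also shows that $V_\theta\cong V_{\theta'}$ exactly when $\theta'\in\{\theta,\theta^{-s}\}$. In particular $V_\theta$ is not self-dual.

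Since $\theta^p=\theta^{-s}$, the module $V_\theta$ is isomorphic to its Frobenius twist. So it has an $\mathbb F_p$-form $V$, which gives an embedding $H\le G$.

The outer automorphism of $H$ takes $V_\theta$ to $V_{\theta^s}\cong V_\theta^*$. Thus we obtain $(s-1)^2/4$ classes of subgroups under $\mathrm{PGL}_n(p)$, and each of these subgroups is self-normalizing in $\mathrm{PGL}_n(p)$. Each class therefore splits into $|\mathrm{PGL}_n(p):G|=n$ classes under $G$. The total is
$$\tfrac14\,n(s-1)^2=\tfrac14n^{5/3}-O(n^{4/3}).$$

It remains to prove that each such $H$ is maximal in $G$. Let $M$ be a maximal subgroup of $G$ containing $H$. We use the fact that a nontrivial projective representation of $H$ in characteristic other than $s$ has degree at least $s^2-s$ [LaS].

### The subgroup $M$ is not geometric

Absolute irreducibility excludes $\mathcal C_1$ and $\mathcal C_3$. The field is prime and $V$ is not self-dual, which excludes $\mathcal C_5$ and $\mathcal C_8$. The two factors of $n=(s+1)(s^2-s+1)$ are coprime, so $n$ is not a prime power, which excludes $\mathcal C_6$.

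Suppose that $M$ lies in $\mathcal C_4$ or $\mathcal C_7$. The group $H$ cannot permute the at most $\log_2n$ tensor factors nontrivially. So it has a nontrivial projective representation of degree at most $\sqrt n<s^2-s$, which is impossible.

Suppose that $M\in\mathcal C_2$. Then $V$ is induced over $\mathbb F_p$ from a proper subgroup of $H$ whose index divides $n$. That subgroup contains a Sylow $s$-subgroup of $H$, so by Tits's lemma it lies in a Borel subgroup. Since $|H:B|=n$, we may take it to be $B$.

Hence $V$ is induced from a character $B\to\mathbb F_p^\times$. This character is trivial on $U=B'$, so it is $\theta$ or $\theta^{-s}$. In either case $\theta^p=\theta$, contrary to $\theta^{s+1}\ne1$.

### The subgroup $M$ equals $H$

We now know that $M\in\mathcal S$. Its socle $S$ contains $H$, because $M/S$ is soluble. The $\tilde S$-module $V$ is absolutely irreducible and not self-dual. As $s$ is large, $S$ is not sporadic.

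If $S=A_m$, then $m\ge s^2-s$. By (F2), $V$ is the fully deleted permutation module. This is self-dual, a contradiction.

Suppose that $S$ is of Lie type in characteristic $\ell\ne s$. An exceptional group has a nontrivial projective representation of degree at most $248$ in characteristic $\ell$. So $S$ is classical, and its natural module has dimension at least $s^2-s$. If $\ell\ne p$, then (F3) contradicts $n=s^3+1$. If $\ell=p$, then (F1) and Steinberg's tensor product theorem show that $V$ is a twist of the natural module or its dual. Since $V$ is not self-dual and is defined over $\mathbb F_p$, this forces $S=G$, a contradiction.

So $S$ is of Lie type in characteristic $s$. It is not of type $A_1$, because $H$ has nonabelian Sylow $s$-subgroups. By [LaS], every other such group has minimal cross-characteristic degree $\gg s^4$, except for
$$\mathrm{PSL}_3(s),\ \mathrm{PSL}_4(s),\ \mathrm{PSp}_4(s),\ \mathrm{PSU}_3(s),\ \mathrm{PSU}_4(s),\ \mathrm{PSp}_6(s),\ G_2(s).$$
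The first three have order prime to $s^2-s+1$, so they do not contain $H$. The prime $p>s^3$ divides the order of none of the others, so we may use ordinary character degrees.

- For $\mathrm{SU}_4(s)$, the nontrivial degrees at most $n$ are $s^3-s^2+s-1$ and $s^3-s^2+s$ [GMST, HM]. Neither equals $n$.
- For $\mathrm{Sp}_6(s)$, they are $(s^3\pm1)/2$ [GMST]. Neither equals $n$.
- The group $G_2(s)$ has exactly one nontrivial irreducible character of degree at most $n$ [Lü2]. That character is therefore self-dual.

Thus $S=H$, and $M=N_G(H)=H$. This completes the proof of Theorem 1. ∎
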